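# Size of nodal domains of a sparse $G(n,p)$ graph: balance at every diverging degree, and its sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Rudelson proved that a given bulk eigenvector of $G(n,p)$, $p\ge n^{-c}$, has two nodal domains of almost equal size. We determine how far this phenomenon extends. As soon as $np\to\infty$, every eigenvector with eigenvalue in the closed support of the semicircle law either has $o(1/p)$ nonzero coordinates, or has asymptotically Gaussian coordinates and two nodal domains of size $(1/2+o(1))n$. This holds whether or not the eigenvector is localized. Consequently, all non-leading eigenvectors are balanced when $np\ge\log n/(\log4-1)$. The constant is sharp. Below it, we find the law of the tails of the extreme eigenvectors and show that balance fails when $n$ is comparable to an integer power of $np$.

## 1. Introduction

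By Courant's theorem, the $k$-th Laplace eigenfunction of a compact manifold has at most $k$ nodal domains. Dekel, Lee and Linial [8] asked what happens on a random graph. There, a nodal domain of a vector $u$ is a connected component of the subgraph induced by $\{u>0\}$ or by $\{u<0\}$. They showed that for constant $p$, two weak domains cover all but $O(1)$ vertices for each non-leading eigenvector of the adjacency matrix $A$ of $G(n,p)$. By [4] and [16], there are exactly two domains when $p\ge n^{-c}$.

Huang and Rudelson [13] proved that these two domains have about $n/2$ vertices each. They treat one eigenvector at a time, in the bulk for $p\ge n^{-c}$ and at the edge for constant $p$. Their bulk argument rests on the asymptotic normality of normalized eigenvectors. Normality is known for $np\ge n^{c}$ in the bulk [7] and at the edge [11]. For arbitrary $np\to\infty$, bulk eigenvectors were recently shown to be delocalized on average [6].

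For $np=O(\log n)$ this approach meets a real obstacle, since some eigenvectors are localized [2, 3]. Almost all coordinates of such a unit vector are $o(n^{-1/2})$, and its nodal domains are decided by tails that carry a vanishing part of its mass.

We study each eigenvector on the scale of its typical coordinate, however small that is. Put $d=np$ and $\sigma=\sqrt{np(1-p)}$. Write $\mathcal L(u)=\frac1n\sum_x\delta_{u(x)}$, let $Z$ be a standard normal variable, and let $\operatorname{dist}$ be the Kolmogorov distance. We call $u$ *$\varepsilon$-balanced* if it has a positive and a negative nodal domain with at least $(\frac12-\varepsilon)n$ vertices each. We write w.h.p. for "with probability tending to one".

**Theorem 1.1** (Bulk and edge case). *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds w.h.p. whenever $p\le1/2$ and $np\to\infty$. Every eigenvector $u$ of $A$ with eigenvalue $|\lambda|\le(2+\delta)\sigma$ satisfies one of two alternatives:*

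1. *$u$ has at most $\varepsilon/p$ nonzero coordinates;*
2. *$u$ is $\varepsilon$-balanced, and $\operatorname{dist}(\mathcal L(u/s),Z)\le\varepsilon$ for some $s\ne0$.*

*If $\liminf np/\log n>1$, the first alternative does not occur.*

The theorem covers every vector of every eigenspace in this range. The first alternative cannot be removed, as isolated vertices show.

Beyond the edge the Gaussian law is replaced by a larger family. Put $\Lambda(\alpha)=\alpha/\sqrt{\alpha-1}$ for $\alpha\ge2$.

**Theorem 1.2** (Outlier case). *Let $p\to0$, $np\to\infty$ and $\varepsilon>0$. W.h.p., the following holds for every eigenvector $u$ with more than $\varepsilon/p$ nonzero coordinates and $|\lambda|/\sigma=\Lambda(\alpha)\in[2+\varepsilon,1/\varepsilon]$. There are $s\ne0$ and a centered infinitely divisible variable $\xi$ of variance one, independent of $Z$, such that*
$$\operatorname{dist}\big(\mathcal L(u/s),\ \xi+Z/\sqrt{\alpha-2}\big)\le\varepsilon .$$
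*Moreover, two nodal domains of opposite signs cover all but $\varepsilon n$ vertices.*

Let $I(\alpha)=\alpha\log\alpha-\alpha+1$ and $b_*=1/I(2)=1/(\log4-1)$. Suppose that $d/\log n\to b\in(0,b_*)$, and let $\alpha_b>2$ solve $bI(\alpha_b)=1$. By [1], w.h.p. the second eigenvalue is $(\Lambda(\alpha_b)+o(1))\sqrt d$, and every point of $[2,\Lambda(\alpha_b)]$ is within $o(1)$ of an eigenvalue of $A/\sqrt d$. Let $\alpha'_b<\alpha_b$ be the least $\alpha\ge2$ with $bI(\alpha)\ge23/24$. Define
$$\theta_n=d^{\,j}/n,\qquad\text{where $j$ is the integer nearest to }\log n/\log d .$$

**Theorem 1.3** (Localized case). *Let $d/\log n\to b\in(0,b_*)$, $E_0>\Lambda(\alpha_b')$ and $\varepsilon>0$. W.h.p., for every non-leading eigenvector $u$ with $|\lambda|/\sqrt d=\Lambda(\alpha)\ge E_0$ there is $s\ne0$ such that $\operatorname{dist}(\mathcal L(u/s),X)\le\varepsilon$, where*
$$X=\frac{\mathrm{Poi}(\mu)-\mu}{\sqrt\mu}+\frac{Z}{\sqrt{\alpha-2}},\qquad\mu=\alpha\theta_n ,$$
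*and the Poisson variable is independent of $Z$. The two largest nodal domains have sizes $(\beta\pm2\varepsilon)n$ and $(1-\beta\pm2\varepsilon)n$, where $\beta=\mathbb P(X>0)$.*

Say that *balance holds* if, for every $\varepsilon>0$, w.h.p. all non-leading eigenvectors are $\varepsilon$-balanced.

**Corollary 1.4** (Sharp threshold). *Let $p\le1/2$.*

1. *If $\liminf np/\log n\ge b_*$, then balance holds.*
2. *If $np/\log n\to b\in(0,b_*)$ and $\theta_n\to\theta\in(0,\infty)$, then for some $\varepsilon>0$, w.h.p. there is a non-leading eigenvector that is not $\varepsilon$-balanced.*
3. *If $np/\log n\to b\in(\frac{23}{24}b_*,b_*)$, then balance holds if and only if $|\log\theta_n|\to\infty$.*

For any $b$, taking $d=(\theta n)^{1/j}$ with $j$ the integer nearest to $\log n/\log(b\log n)$ gives $d/\log n\to b$ and $\theta_n=\theta$. So $b_*$ cannot be lowered, and balance is not monotone in $p$ just below the threshold.

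The failure can be almost total. For $\theta=\alpha_b^{-3/2}$, the second eigenvector has $\beta\le\mu+\mathbb P(Z>\sqrt{\mu(\alpha_b-2)})+o(1)$ with $\mu=\alpha_b^{-1/2}$. This tends to $0$ as $b\to0$, so a single nodal domain can cover any proportion of the graph less than one.

Our results give no rates of convergence, and they do not count the nodal domains of size $o(n)$.

The proofs of Theorems 1.1 and 1.2 use no local law. We first discard a few vertices and split the eigenvector into a uniformly square integrable part and a part $f$ living on $o(n)$ vertices. The latter acts as a source in the equation for the former. There are only $e^{o(n)}$ essentially different sources, so all of them can be controlled at once, as in the net arguments of [17]. Inside $[-2,2]$, a nonzero source would produce a response of infinite variance, so it must vanish. Outside this interval it produces the variable $\xi$.

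The equation without a source is handled by a volume computation. This step follows the entropy method that Backhausz and Szegedy [5] introduced for random regular graphs of fixed degree (see also [9]). A perturbation of the eigenvector by noise shaped by the resolvent is used in [12] in the same setting.

For Theorem 1.3 we start from the localization theorem of Alt, Ducatez and Knowles [3]. We follow the eigenvector from its center out to the typical distance in the graph, with relative error $o(1)$.

### 1.1. Notation

The letters $c,C$ denote constants that may change from line to line. For $v\in\mathbb R^n$ we write $\langle v\rangle=\frac1n\sum_xv(x)$ and $\|v\|^2=\langle v^2\rangle$. The Euclidean norm is $|v|=\sqrt n\|v\|$. Products and functions of vectors are taken coordinatewise, and $v=o(a)$ means $\|v\|=o(|a|)$. The set of neighbors of $S$ is $N(S)$. The principal submatrix of $M$ on $S$ is $M_S$. Put $\chi_L(t)=\max(-L,\min(t,L))$.

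Let $J$ be the all-ones matrix and $H=(A-p(J-\mathrm{Id}))/\sigma$. The off-diagonal entries of $H$ are centered, have variance $1/n$, and are bounded by $1/\sigma$. Let $\rho$ be the semicircle law on $[-2,2]$, and put
$$\bar\varphi=\int\varphi\,d\rho,\qquad \operatorname{sd}(\varphi)^2=\int\varphi^2d\rho-\bar\varphi^2.$$
For $|E|>2$, let $m\in(-1,1)$ solve $m+1/m=E$. If $|E|=\Lambda(\alpha)$, then $m^2=1/(\alpha-1)$, and
$$\bar\varphi=m,\qquad\operatorname{sd}(\varphi)=|m|/\sqrt{\alpha-2}\qquad\text{for }\varphi(t)=1/(E-t).\tag{1.1}$$

A sequence of sets is *small* if their sizes are $o(n)$. A sequence of vectors is *spread* if $\lim_{L\to\infty}\limsup_n\|v1_{|v|>L}\|=0$. Sums of spread sequences are spread, and a spread sequence is $o(1)$ on small sets. If $\mathcal L(v)$ converges to the law of $X$, then $v$ is spread if and only if $\|v\|^2\to\mathbb EX^2<\infty$.

We also use the standard splitting principle: *if $\|v\|=O(1)$, then along a subsequence there is a small set $S$ such that $v1_{S^c}$ is spread.* To see this, make $\mathcal L(v)$ converge and take $S=\{|v|>L_n\}$ with $L_n\to\infty$ slowly.

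## 2. Bulk and edge eigenvectors

Throughout this section, $p\le1/2$ and $d\to\infty$.

### 2.1. A typical sample of the graph

Fix a constant $\Delta\ge2$, and let $D$ be the set of vertices of degree greater than $\Delta d$. The following standard facts are proved in the Appendix.

**Lemma 2.1.** *There is a constant $C_0\ge2$ such that for every $\varepsilon>0$ and $\varphi\in C_0(\mathbb R)$, the following hold w.h.p.*

(a) *$\|H_{D^c}\|_{op}\le C_0$, $|D|\le\varepsilon/p$ and $|N(D)|\le\varepsilon n$.*

(b) *$\frac1n\sum_x\big(|\varphi(H)_{xx}-\bar\varphi|+\max_{y\ne x}|\varphi(H)_{xy}|\big)\le\varepsilon$.*

(c) *Let $Y'\subset Y$ and $|Y|\le1/p$. At least $n/5$ vertices outside $Y$ have no neighbor in $Y$. At least $(p|Y'|/4-\varepsilon)n$ vertices outside $Y$ have exactly one neighbor in $Y$, and this neighbor lies in $Y'$.*

(d) *Any two disjoint sets of size at least $\varepsilon n$ are joined by an edge.*

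(e) *If $d\ge(1+\varepsilon)\log n$, then for every nonempty $Y$ with $|Y|\le1/p$, some vertex outside $Y$ has exactly one neighbor in $Y$.*

Lemma 2.1, and Lemmas 2.2 and 2.4 below, each give an event of high probability for every choice of parameters. We restrict the parameters to countable sets. Numbers are rational. The function $\varphi$ ranges over a dense subset of $C_0(\mathbb R)$ closed under squaring. The *test function* $h$ ranges over a symmetric convergence-determining family of $1$-Lipschitz functions bounded by $1$.

By the Borel–Cantelli lemma, every subsequence of $n$ has a further subsequence along which, almost surely, each of these events holds eventually. We call such a sequence of graphs *typical*.

If one of our theorems failed with probability bounded below along a subsequence, it would fail infinitely often on some typical sequence. It therefore suffices to show that any sequence of eigenvectors of a typical sequence has a subsequence satisfying the conclusion. We pass to subsequences freely.

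### 2.2. Sources on a small set

For a set $S$, let $\Pi$ be the orthogonal projection onto the vectors that vanish on $S$ and have zero sum. Put $K=\Pi H\Pi$. For $f$ supported on $S$, define
$$g=(Hf)1_{S^c},\qquad\xi=\sum_y\eta_yf(y),$$
where the $\eta_y$ are independent copies of $H_{12}$. Then $\mathbb E\xi=0$ and $\mathbb E\xi^2=\|f\|^2$. For deterministic $S$ and $f$, the coordinates of $g$ on $S^c$ are independent copies of $\xi$, and they are independent of $K$. Put
$$\xi_L=\chi_L(\xi)-\mathbb E\chi_L(\xi),\qquad g_L=(\chi_L(g)-\mathbb E\chi_L(\xi))1_{S^c}.$$
Primes denote the same objects for a second vector $f'$, built with the same $\eta_y$.

**Lemma 2.2.** *Fix $\varphi\in C_0(\mathbb R)$, a test function $h$, and $L,\varepsilon>0$. There is $\delta>0$ such that w.h.p., for all $S\supset D$ with $|S|\le\delta n$ and all $f,f'$ supported on $S\setminus D$ with $\|f\|,\|f'\|\le L$,*
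$$\Big|\langle h(\varphi(K)g_L)\rangle-\mathbb Eh\big(\bar\varphi\,\xi_L+\operatorname{sd}(\varphi)(\mathbb E\xi_L^2)^{1/2}Z\big)\Big|\le\varepsilon,\tag{2.1}$$
$$\big|\langle g'_L\,\varphi(K)g_L\rangle-\bar\varphi\,\mathbb E\xi'_L\xi_L\big|\le\varepsilon.\tag{2.2}$$

*Proof.* The rank of $K-H$ is at most $2\delta n+2$. The same is true of the difference of their resolvents at $z\notin\mathbb R$, whose norm is at most $2/|\operatorname{Im}z|$. The functions $(t-z)^{-1}$ span a dense subspace of $C_0(\mathbb R)$. Hence $n^{-1}\|\varphi(K)-\varphi(H)\|_{HS}^2$ is small for small $\delta$, uniformly in $S$.

Let $\gamma>0$. By Lemma 2.1(b), if $\delta$ is small enough, then w.h.p. all $S$ with $|S|\le\delta n$ satisfy
$$\frac1n\sum_x\Big(|\varphi(K)_{xx}-\bar\varphi|+\big|\varphi^2(K)_{xx}-\overline{\varphi^2}\big|+\max_{y\ne x}|\varphi(K)_{xy}|\Big)\le\gamma.\tag{2.3}$$

Now fix $S,f,f'$, and condition on a matrix $K$ satisfying (2.3). For $x\notin S$,
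$$(\varphi(K)g_L)(x)=\varphi(K)_{xx}g_L(x)+\sum_{y\notin S\cup\{x\}}\varphi(K)_{xy}g_L(y).$$
The last sum is independent of $g_L(x)$ and has variance $(\varphi^2(K)_{xx}-\varphi(K)_{xx}^2)\mathbb E\xi_L^2$. By the Berry–Esseen theorem in the Wasserstein metric, it is within $CL\max_{y\ne x}|\varphi(K)_{xy}|$ of the normal law with this variance. So for small $\gamma$ and $\delta$, the conditional mean of the difference in (2.1) is at most $\varepsilon/4$ in absolute value. The same holds in (2.2), where the mean of the first term is $\mathbb E\xi_L'\xi_L\cdot\frac1n\sum_{x\notin S}\varphi(K)_{xx}$.

Changing $tn$ of the independent pairs $(g_L(x),g'_L(x))$ changes either expression by at most $C\sqrt t$, where $C=C(L,\varphi)$. By concentration for the Hamming distance in product spaces [15], both inequalities hold with $\varepsilon/2$ outside an event of conditional probability $Ce^{-cn}$. The constant $c$ does not depend on $\delta$.

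On the event of Lemma 2.1(a), both expressions are Lipschitz in $(f,f')$ for $\|\cdot\|$, with a constant depending only on $L,\varphi,C_0$. It is therefore enough to consider a net of size $C^{|S|}$ for each $S$. The union bound over $S$ and the net costs $\exp(O(\delta\log(1/\delta))n)$, which is less than $e^{cn/2}$ for small $\delta$. ∎

**Corollary 2.3.** *Along a typical sequence, let $S\supset D$ be small, and let $f$ be supported on $S\setminus D$ with $\|f\|=O(1)$. Suppose that $g$ is spread and that $\xi$ converges in law to $\xi_\infty$. Then $\mathbb E\xi_\infty=0$ and $\kappa^2:=\mathbb E\xi_\infty^2<\infty$. For every continuous $\varphi$, the vector $w=\varphi(K)g$ vanishes on $S$, is spread, and satisfies*
$$\mathcal L(w)\to\bar\varphi\,\xi_\infty+\operatorname{sd}(\varphi)\kappa Z,\qquad\|w\|^2\to\kappa^2\int\varphi^2d\rho .$$
*If moreover the variables $\xi^2$ are uniformly integrable, then $(Hw)1_{S\setminus D}=\bar\varphi f+o(1)$.*

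*Proof.* The claims about $\xi_\infty$ follow from $\mathbb E\xi^2=O(1)$. Since $\|K\|_{op}\le C_0$, we may assume that $\varphi$ belongs to our countable family. Since $g$ is spread, $\limsup_n\|g-g_L\|\to0$ as $L\to\infty$. Thus (2.1) gives the limit law, and (2.2), applied to $\varphi^2$ and $f'=f$, gives the limit of the norm. The latter equals the second moment of the limit law, so $w$ is spread.

Let $f'$ be supported on $S\setminus D$ with $\|f'\|\le1$. Then $\langle f'Hw\rangle=\langle g'w\rangle$ and $\|g'\|\le C_0$. The vector $g'-\chi_L(g')$ has bounded norm and at most $C_0^2n/L^2$ nonzero coordinates. Also $|\mathbb E\chi_L(\xi')|\le1/L$. As $w$ is spread, replacing $g',g$ by $g'_L,g_L$ changes $\langle g'w\rangle$ by an amount that vanishes when $n\to\infty$ and then $L\to\infty$.

For the same reason, uniform integrability lets us replace $\mathbb E\xi_L'\xi_L$ by $\mathbb E\xi'\xi=\langle f'f\rangle$. Hence (2.2) gives $\langle f'Hw\rangle=\bar\varphi\langle f'f\rangle+o(1)$ uniformly in $f'$, which is the last claim. ∎

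### 2.3. The volume of the set of approximate eigenvectors

One approximate eigenvector is surrounded by an ellipsoid of them, whose volume is given by the semicircle law. We compare this volume with its expectation.

**Lemma 2.4.** *For every $\gamma\in(0,1)$ there is $\tau>0$ with the following property. Fix $M$ and a test function $h$. W.h.p., there are no $S\supset D$ with $|S|\le\tau n$, no $E\in[-1/\gamma,1/\gamma]$ and no $r$ vanishing on $S$ such that*
$$\|r\|_\infty\le M,\qquad\big|\|r\|-1\big|\le\tau^2,\qquad|\langle r\rangle|\le\tau^2,\qquad\|\Pi(H-E)r\|\le\tau^2,$$
*and either $|E|\ge2+\gamma$ or $\langle h(r)\rangle\ge\mathbb Eh(Z)+\gamma$.*

*Proof.* We work in $\mathbb R^{S^c}$, extend vectors by zero, and write $H$ for $H_{S^c}$. The symbol $o_\tau(1)$ denotes a quantity that vanishes when $n\to\infty$ and then $\tau\to0$. Its limit in $n$ is bounded independently of $M$ and $h$.

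Suppose that $(S,E,r)$ exists. There is a bounded number $q$ with $\|(H-E)r-q1_{S^c}\|\le\tau^2$. Replacing $\tau^2$ by $2\tau^2$, we may assume that $E,q\in n^{-1}\mathbb Z$.

Put $M_1=8M^4+1$, and choose $M_2$ so that $\langle w^4\rangle\le M_1$ implies $(C_0+2/\gamma)\|w-\chi_{M_2}(w)\|\le\tau^2$. Put $\tau_1=\tau+3\tau^2$. Let $\Omega=\Omega(S,E,q)$ be the set of $w$ with
$$\big|\|w\|-1\big|\le2\sqrt\tau,\qquad|\langle w\rangle|\le2\sqrt\tau,\qquad\langle w^4\rangle\le M_1,\tag{2.4}$$
$$\|(H-E)\chi_{M_2}(w)-q1_{S^c}\|\le\tau_1.\tag{2.5}$$
In the case $\langle h(r)\rangle\ge\mathbb Eh(Z)+\gamma$, we add to (2.4) the condition $\langle h(w)\rangle\ge\mathbb Eh(Z)+\gamma/2$, and put $\iota=\gamma^2/40$. Otherwise we put $\iota=0$.

*Lower bound on the volume.* Let $B=((H-E)^2+\tau)^{-1/2}$, and let $\zeta$ be uniform in the ball $\|\zeta\|\le\tau$. Then $\|B\zeta\|\le\sqrt\tau$ and $\|(H-E)B\zeta\|\le\tau$. The rows of $B$ have Euclidean norm at most $\tau^{-1/2}$, so $\mathbb E\langle(B\zeta)^4\rangle\le4\tau^2$. Hence at least half of the ellipsoid $\{r+B\zeta\}$ lies in $\Omega$.

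By interlacing, the spectral distribution of $H$ is within $O(\tau)+o(1)$ of $\rho$, and it is supported on $[-C_0,C_0]$. Computing $\det B$, we get
$$\tfrac1n\log\operatorname{vol}\Omega\ge\log(\tau\sqrt{2\pi e})-U(E)-o_\tau(1),\qquad U(E)=\int\log|E-t|\,d\rho(t).\tag{2.6}$$

*A small ball estimate.* Fix $S,E,q$, and fix a vector $w$ with $\|w\|_\infty\le M_2$, $\|w\|=1+o_\tau(1)$ and $\langle w\rangle=o_\tau(1)$. Put $b=Ew+q1_{S^c}$. We claim that
$$\tfrac1n\log\mathbb P(\|Hw-b\|\le\tau_1)\le\log\tau+\tfrac12-\tfrac{E^2}4+o_\tau(1).\tag{2.7}$$
On this event $w\cdot Hw=n(E+o_\tau(1))$. Its indicator is therefore at most
$$e^{n(1/2-E^2/2+o_\tau(1))}\exp\Big(\tfrac E2w\cdot Hw-\frac{|Hw-b|^2}{2\tau_1^2}\Big).$$
Let $\omega$ have independent $N(0,\tau_1^{-2})$ coordinates. The expectation of the last exponential is at most
$$\mathbb E_\omega\prod_{x<y}\big|\mathbb Ee^{z_{xy}H_{xy}}\big|,\qquad z_{xy}=Ew_xw_y+i(\omega_xw_y+\omega_yw_x).$$

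Let $Q=\{x\in S^c:|\omega_x|\le\sigma^{1/4}\}$. If $|z|\le C\sigma^{1/4}$, then Taylor expansion and $\mathbb E|H_{xy}|^3\le1/(n\sigma)$ give
$$|\mathbb Ee^{zH_{xy}}|\le\exp\big(\operatorname{Re}(z^2)/(2n)+o(1/n)\big).$$
We use this with $z=z_{xy}$ when $x,y\in Q$. For the other pairs we first replace $z_{xy}$ by its real part, which only increases the factor. Next,
$$\sum_{x<y,\ x,y\in Q}(\omega_xw_y+\omega_yw_x)^2\ge|\omega1_Q|^2|w1_Q|^2-2\sum_{x\in Q}\omega_x^2w_x^2.$$
The product is therefore at most
$$\exp\Big(\tfrac{nE^2}4\|w\|^4-\tfrac12\|w1_Q\|^2|\omega1_Q|^2+o(n)\Big).$$

The event $|S^c\setminus Q|>n\sigma^{-1/4}$ has probability smaller than $e^{-Cn}$ for every $C$. Outside it, $\|w1_Q\|^2=\|w\|^2-o(1)$. Integrating the coordinates of $\omega$ one at a time then gives the factor $(\tau_1/\|w\|+o(1))^{|S^c|}$. This proves (2.7).

*Comparison.* Compare Lebesgue measure with the standard Gaussian measure and apply Hoeffding's inequality to $h$. This shows that the set defined by (2.4) has volume at most $\exp(n(\log\sqrt{2\pi e}-\iota+o_\tau(1)))$. By Fubini's theorem and (2.7), applied to $\chi_{M_2}(w)$,
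$$\tfrac1n\log\mathbb E\operatorname{vol}\Omega\le\log(\tau\sqrt{2\pi e})+\tfrac12-\tfrac{E^2}4-\iota+o_\tau(1).$$

There are $e^{o_\tau(1)n}$ choices of $(S,E,q)$. By Markov's inequality, w.h.p. the same bound holds for $\frac1n\log\operatorname{vol}\Omega$ for all of them. Together with (2.6), this gives
$$\big(\tfrac{E^2}4-\tfrac12-U(E)\big)+\iota\le o_\tau(1).$$
The bracket vanishes on $[-2,2]$, and is positive and increasing in $|E|$ outside this interval. In both cases of the lemma, the left side is thus bounded below by a positive function of $\gamma$. For small $\tau$ this is a contradiction. ∎

**Corollary 2.5.** *Along a typical sequence, let $S\supset D$ be small, and let $r$ be spread and vanish on $S$. Suppose that $\langle r\rangle\to0$, $\|r\|\to s>0$ and $(K-E)r=o(1)$ for a fixed $E$. Then $|E|\le2$ and $\mathcal L(r/s)\to Z$.*

*Proof.* Otherwise, along a subsequence, there are $\gamma$ and $h$ with $|E|\ge2+\gamma$ or $\langle h(r/s)\rangle\ge\mathbb Eh(Z)+2\gamma$. We may assume that $|E|\le1/\gamma$. Take $\tau$ from Lemma 2.4. Since $r$ is spread, $\chi_M(r/s)$ contradicts that lemma for a large fixed $M$. ∎

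### 2.4. The law of the coordinates

**Proposition 2.6.** *Along a typical sequence, let $Au=\lambda u$, where $|\operatorname{supp}u|\ge1/p$ and $E_n:=(\lambda+p)/\sigma\to E\in\mathbb R$. Along a subsequence, there are numbers $s_n\ne0$ such that $\mathcal L(u/s_n)$ converges to $Z$ if $|E|\le2$, and to $\xi+Z/\sqrt{\alpha-2}$ if $|E|=\Lambda(\alpha)>2$. Here $\xi$ is centered, has variance one and is independent of $Z$. It is infinitely divisible if $p\to0$.*

*Proof.* The assumption on the support lets us normalize $u$ so that
$$p\sum_y\min\big(u(y)^2/\sigma^2,\,1\big)=1.\tag{2.8}$$
We use the identity $(A+p\,\mathrm{Id})/\sigma=H+(p/\sigma)J$.

*Step 1. Removal of the largest coordinates.* Let $Y=\{|u|>\sigma\}$ and $\tilde u=u1_{(Y\cup D)^c}$. By (2.8), $|Y|\le1/p$ and $\|\tilde u\|\le1$. Outside the small set $Y\cup D\cup N(D)$, the eigenvalue equation reads
$$\sigma^{-1}A(u1_Y)+q=E_n\tilde u-H\tilde u,$$
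where $q$ is a constant. On these vertices, the right side has bounded norm.

By Lemma 2.1(c), the first term vanishes at $n/5-o(n)$ of them, so $q=O(1)$. Hence $\sigma^{-1}A(u1_Y)$ also has bounded norm there.

Fix an integer $\ell$. Split $Y$ into the classes $Y_i=\{2^i<|u|/\sigma\le2^{i+1}\}$ for $0\le i<\ell$, and $Y_\ell=\{|u|/\sigma>2^\ell\}$. At a vertex whose only neighbor in $Y$ belongs to $Y_i$, we have $|\sigma^{-1}A(u1_Y)|\ge2^i$. So Lemma 2.1(c) gives
$$\sum_{i\le\ell}4^i\big(p|Y_i|/4-o(1)\big)\le C,$$
where $C$ does not depend on $\ell$. Consequently, there is a sequence $M_n\to\infty$ with $p\sum_y\min(u(y)^2/\sigma^2,M_n^2)\le C$.

Put $T=D\cup\{|u|>M_n\sigma\}$ and $u'=u1_{T^c}$. Then $p|T|\to0$, the set $N(T)$ is small, and $\|u'\|=O(1)$. Also, $u'$ satisfies (2.8) up to $o(1)$. Outside $T\cup N(T)$,
$$E_nu'=Hu'+(d/\sigma)\langle u'\rangle.\tag{2.9}$$
The constant in (2.9) must be bounded. Since $d/\sigma\to\infty$, it follows that $\langle u'\rangle\to0$.

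*Step 2. The source.* By the splitting principle, $u'=u_0+f$, where $f$ is the restriction of $u'$ to a small set and $u_0$ is spread. Apply the principle again to $(Hf)1_{D^c}$. We obtain a small set $S\supset\operatorname{supp}f\cup T\cup N(T)$ such that $g=(Hf)1_{S^c}$ is spread. We may assume that the variable $\xi$ associated with $f$ converges in law to $\xi_\infty$, of variance $\kappa^2$.

Put $u_1=u1_{S^c}=u_0+o(1)$. Then $\langle u_1\rangle\to0$. Corollary 2.3 with $\varphi=1$ gives $\langle g\rangle\to0$ and $\|g\|\to\kappa$. Applying $\Pi$ to (2.9), we get
$$(E-K)u_1=g+o(1).\tag{2.10}$$
The measures $\mathcal L(u)$ and $\mathcal L(u_1)$ have the same limit points. We may assume that $\|u_1\|\to s$.

We claim that $s$ and $\kappa$ are not both zero. If $s=0$, then $f$ satisfies (2.8) up to $o(1)$. On the other hand,
$$|\mathbb Ee^{it\xi}|^2\le\exp\Big(-p\sum_y\big(1-\cos(tf(y)/\sigma)\big)\Big).$$
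If also $\kappa=0$, the sum in the exponent, multiplied by $p$, tends to zero uniformly for $|t|\le1$. This is impossible, because $\int_0^1(1-\cos ta)\,dt\ge c\min(a^2,1)$.

*Step 3. The case $|E|\le2$.* Let $\varphi_\eta(t)=(E-t)/((E-t)^2+\eta^2)$. Since $|(E-t)\varphi_\eta(t)|\le1$, (2.10) gives $\|\varphi_\eta(K)g\|\le s+o(1)$. By Corollary 2.3,
$$\kappa^2\int\varphi_\eta^2\,d\rho\le s^2\qquad\text{for all }\eta>0.$$
As $\eta\to0$, the integral increases to $\int(E-t)^{-2}d\rho(t)$. This is infinite for $|E|\le2$, including at the endpoints. Thus $\kappa=0$, so $g=o(1)$ and $s>0$. Corollary 2.5 now gives $\mathcal L(u_1/s)\to Z$.

*Step 4. The case $|E|>2$.* Let $\varphi$ be continuous and equal to $1/(E-t)$ on $[-2,2]$, and put $w=\varphi(K)g$. The function $(E-t)\varphi(t)-1$ vanishes on $[-2,2]$, so Corollary 2.3 gives $(E-K)w=g+o(1)$.

The vector $r=u_1-w$ is spread, has mean $o(1)$, and satisfies $(E-K)r=o(1)$. By Corollary 2.5, $r=o(1)$. In particular $\kappa>0$, since otherwise $s=0$ as well. By Corollary 2.3 and (1.1),
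$$\mathcal L\big(u/(m\kappa)\big)\to\xi_\infty/\kappa+Z/\sqrt{\alpha-2}.$$
If $p\to0$, each summand of $\xi$ is $O(\sqrt p)$ with probability $1-p$. The summands then form a null array, so $\xi_\infty$ is infinitely divisible. ∎

*Proof of Theorems 1.1 and 1.2.* Suppose first that $Y=\operatorname{supp}u$ has fewer than $1/p$ elements. By the eigenvalue equation, no vertex outside $Y$ has exactly one neighbor in $Y$. Lemma 2.1(c) gives $p|Y|\to0$, and Lemma 2.1(e) excludes this case if $\liminf d/\log n>1$.

Otherwise Proposition 2.6 applies. Its limit laws are continuous, so the convergence holds in the Kolmogorov distance. They also give positive mass to both half-lines. By Lemma 2.1(d), the subgraph induced by a set of at least $cn$ vertices has a component containing all but $o(n)$ of them. Hence each of $\{u>0\}$ and $\{u<0\}$ is a single nodal domain up to $o(n)$ vertices. This proves Theorem 1.2.

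For Theorem 1.1, choose $\delta$ so that $\operatorname{dist}(Z+\sqrt{\alpha-2}\,\xi,Z)\le\varepsilon/2$ whenever $\Lambda(\alpha)\le2+\delta$ and $\mathbb E\xi^2=1$. This is possible by Chebyshev's inequality. ∎

## 3. Localized eigenvectors

In this section $d/\log n\to b\in(0,b_*)$. We take $\Delta$ so large that w.h.p. $D=\varnothing$. Put $\hat A=A/\sqrt d$. Then w.h.p. $\|H\|_{op}\le C_0$, and in operator norm
$$\hat A=H+(\sqrt d/n)J+O(n^{-1/2}).\tag{3.1}$$

### 3.1. Outline of the proof

For $\nu\in(0,1/24)$ and $\kappa\in(0,1)$, define
$$\alpha^*=\max\big\{\inf\{\alpha:\mathbb P(\deg(1)\ge\alpha d)\le n^{\nu-1}\},\ 2+\kappa\big\},\qquad V=\{x:\deg x\ge\alpha^*d\}.$$
We use the following results of [3]: Theorem 1.1, Remarks 1.2 and 2.7, and the spectral gap estimate of Section 3.

**Theorem 3.1** (Alt, Ducatez, Knowles). *There is $c>0$ such that the following hold w.h.p.*

1. *Let $u$ be a non-leading eigenvector of $\hat A$ with $|u|=1$ and eigenvalue $E$, where $|E|\ge\Lambda(\alpha^*)+\kappa$. Then there is $v\in V$ with*
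$$|E|=\Lambda(\deg(v)/d)+o(1),\qquad|u(v)|\ge c,\qquad|u1_{V\setminus\{v\}}|\le n^{-c}.$$
2. *The largest eigenvalue of $\hat A_{V^c}$ is $(1+o(1))\sqrt d$. All the others are at most $\Lambda(\alpha^*)+\kappa/2$ in absolute value.*

We fix $\nu$ close to $1/24$ and $\kappa$ small, so that $\Lambda(\alpha^*)+\kappa\le E_0$ for large $n$.

Passing to a subsequence, assume that $\theta_n\to\theta\in[0,\infty]$. Put $k=j$ if $\theta=0$, and $k=j-1$ otherwise. In all cases,
$$d^k/n\to0,\qquad d^{k+1}/n\ge c,\qquad C^k=n^{o(1)}.$$
Let $S_i$ and $B_i$ be the sphere and the ball of radius $i$ around $v$. Then $S_k$ is the last small sphere.

The proof has three steps. We first describe the ball $B_k$. We then solve the eigenvalue equation on a spanning tree, and show that the solution is nearly constant on each sphere. Finally, we treat $S_k$ as a source and apply Corollary 2.3. The Poisson variable in Theorem 1.3 is the number of neighbors of a typical vertex in $S_k$.

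### 3.2. A typical ball

Put $r=k-3$ and consider the breadth-first search tree of $B_r$ rooted at $v$. For a function $f$ on this tree, define
$$(Pf)(x)=\frac1d\sum_{y\text{ child of }x}f(y).$$
Put $\epsilon(x)=P1(x)-1$ on $B_{r-1}$, and $\epsilon=0$ on $S_r$. Let $O_i\subset S_i$ be the set of endpoints of those edges inside $B_r$ that are not in the tree. Finally, put
$$F=(n/|S_k|)^{1/2}1_{S_k},\qquad g=(HF)1_{B_k^c}.$$

**Lemma 3.2.** *W.h.p., $|V|\le n^{1/20}$, and the following hold uniformly in $v\in V$.*

(a) *$|S_i|=(1+o(1))\deg(v)\,d^{i-1}$ for $1\le i\le k$.*

(b) *$P1\le C$, $P(\epsilon^2)\le C/d$ and $|P^2\epsilon|\le C/d$ everywhere on the tree.*

(c) *$|O_i|\le C(d^{2i+2}/n+\log n)$. For $1\le i\le k/3$, we have $O_i=S_i\cap V=\varnothing$.*

(d) *$\langle g^4\rangle\le C$, and*
$$\hat A1_{S_i}=\sqrt d\,1_{S_{i-1}}+d^{-1/2}1_{S_{i+1}}+o(\|1_{S_i}\|)\qquad(k-4\le i<k),$$
$$(H1_{S_k})1_{B_k}=\sqrt d\,1_{S_{k-1}}+o(\|1_{S_k}\|).$$

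*Proof.* We have $\mathbb E|V|\le n^{\nu+o(1)}$. It therefore suffices to bound the probability of failure by $n^{-1/4}$, conditionally on $N(v)$ with $2d\le\deg v\le\Delta d$. We may disregard the event $D\neq\varnothing$.

(a) Given $S_0,\dots,S_i$, the size of $S_{i+1}$ is binomial with parameters $n-|B_i|$ and $1-(1-p)^{|S_i|}$. By Chernoff's bound, with probability $1-n^{-10}$,
$$|S_{i+1}|=d|S_i|\big(1+O(d^{-i/2}+d^{i+1}/n)\big).$$
The errors sum to $o(1)$ over $1\le i<k$.

(b) Stop the search if a vertex has more than $\Delta d$ children or if more than $n/d$ vertices have been found. By (a), this does not happen in $B_r$. Given the past, the number $c_y$ of children of the next explored vertex is binomial with mean $d+O(1)$. On $\{c_y\le\Delta d\}$, the variable $(c_y-d)^2/d$ has uniformly exponential tails.

Apply Bernstein's inequality to the $O(d)$ children and the $O(d^2)$ grandchildren of a vertex $x$, omitting those in $S_r$. With probability $1-n^{-10}$,
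$$\sum_{\text{children}}(c_y-d)^2\le Cd^2,\qquad\Big|\sum_{\text{grandchildren}}(c_y-d)\Big|\le Cd^2 .$$
These are the required bounds.

(c) Given the tree, the pairs not tested by the search are independent edges with probability $p$. Such pairs lie in equal or adjacent spheres. Chernoff's bound gives the estimate of $|O_i|$, and the expected number of non-tree edges meeting $B_{\lfloor k/3\rfloor}$ is at most $n^{-1/3+o(1)}$.

Given the past, the degree of a newly found vertex is dominated by $1+\mathrm{Bin}(n,p)$. So the expected number of other vertices of $V$ in this ball is at most $n^{1/3+\nu-1+o(1)}$.

(d) Let $X_i(x)$ be the number of neighbors of $x$ in $S_i$, and put $\mu_i=p|S_i|$. For $k-6\le i<k$, we have $cd^{-6}\le\mu_i=o(1)$. Also $c\le\mu_k=o(d)$.

Given $S_0,\dots,S_i$, the edges that avoid $B_{i-1}$ are still independent. For $k-6\le i\le k$, Chebyshev's inequality gives, with probability $1-d^C/n$,
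$$\sum_{x\notin B_i}X_i(x)(X_i(x)-1)\le2n\mu_i^2,\qquad\sum_{x\in S_i}(X_i(x)-\mu_i)^2\le2(\mu_i+1)|S_i|.\tag{3.2}$$
Indeed, each mean is at most half of the stated bound, and each variance is $O(nd^4)$. The same argument gives $\langle g^4\rangle\le C$, since $g=(1+o(1))(X_k-\mu_k)/\sqrt{\mu_k}$ outside $B_k$.

As $n\mu_i=d|S_i|$, (3.2) proves the asserted expansions on $S_i$ and, for $i<k$, on $S_{i+1}$. On $S_{i-1}$ we have $X_i=\deg-X_{i-1}-X_{i-2}$, and by (3.2) the last two terms are $o(d)$ in root mean square. W.h.p., all degrees are at most $\Delta d$, and all but $ne^{-d^{1/4}}$ of them are $d+O(d^{2/3})$. Thus $X_i=(1+o(1))d$ in mean square on $S_{i-1}$.

Finally, the centering in $H1_{S_k}$ contributes $o(\|1_{S_k}\|)$ on $B_{k-1}$, because $\mu_k=o(d)$. ∎

From now on we work along a typical sequence on which Theorem 3.1 and Lemma 3.2 also hold. Let $u,E,v$ be as in Theorem 3.1, with $|E|=\Lambda(\alpha)$ and $m+1/m=E$. We may assume that $E$ converges. Note that $\deg(v)/d=\alpha+o(1)$ and $m^2(\alpha^*-1)\le1-c$.

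### 3.3. Concentration on the spheres

Define a function $t$ on $B_r\setminus\{v\}$, starting from the leaves. Put $t(x)=0$ if $x\in S_r$ or if $x$ has at least $\alpha^*d$ children. Otherwise put
$$1+t(x)=\frac1{1-m^2(\epsilon(x)+Pt(x))}.\tag{3.3}$$
Let $\pi(x)$ be the product of $1+t$ along the tree path from $v$ to $x$, with $v$ omitted.

The function equal to $(m/\sqrt d)^i\pi$ on $S_i$ solves the eigenvalue equation of the tree at every $x\in B_{r-1}\setminus V$. Indeed, after division by its value at $x$, the parent contributes $1/m-m(\epsilon+Pt)$ and the children contribute $m(1+\epsilon+Pt)$.

**Lemma 3.3.** *The function $t$ is well defined, and $c\le1+t\le C$. Uniformly in $1\le i\le r$,*
$$\sum_{x\in S_i}(\pi(x)-1)^2=o(d^i),\qquad\sum_{x\in S_i}\pi(x)^4\le Cd^i.$$

*Proof.* By Lemma 3.2(b) and the Cauchy–Schwarz inequality, $|P\epsilon|\le Cd^{-1/2}$. Put $\gamma=\kappa/2$. Since $P^21\le P1+P\epsilon$, we have $P(P1+\gamma)\le(1+\gamma)(P1+\gamma)$ for large $n$. Hence $\|P^i\|_{\infty\to\infty}\le C(1+\gamma)^i$. As $m^2\le1/(1+\kappa)$, the operator $(1-m^2P)^{-1}$ is bounded in the supremum norm.

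Put $z=Pt$ and $q=t-m^2(\epsilon+z)$. Then
$$z=(1-m^2P)^{-1}(m^2P\epsilon+Pq).\tag{3.4}$$
Suppose that $|z|\le d^{-1/3}$ at all strict descendants of $x$. At those descendants where (3.3) is used, its denominator lies in $[c,C]$, so $|q|\le C(\epsilon+z)^2$. The same bound holds at the others, where either $q=0$ or $\epsilon\ge1$. Thus $|Pq|\le Cd^{-2/3}$ at $x$ and below it, and (3.4) gives $|z(x)|\le Cd^{-1/2}$.

By induction from the leaves, $t$ is well defined, $c\le1+t\le C$, and $|z|\le Cd^{-1/2}$ everywhere. It follows that $P(t^2)$ and $P|q|$ are $O(1/d)$. Applying $P$ to (3.4) then gives $Pz=O(1/d)$.

Fix $s\in\{0,1,2,4\}$, and define
$$Tf=P\big((1+t)^sf\big),\qquad W_i=T^i1(v)=d^{-i}\sum_{x\in S_i}\pi(x)^s.$$
On $B_{r-1}$, the function $e=T1-1$ equals $\epsilon+sz+O(1/d)$. The Cauchy–Schwarz inequality and the bounds above give
$$Te=P\epsilon+O(1/d)\ \text{ on }B_{r-2},\qquad T^2e=P^2\epsilon+O(1/d)=O(1/d)\ \text{ on }B_{r-3}.$$
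Therefore $W_1$ and $W_2$ both equal $\deg(v)/d+O(d^{-1/2})$. For $2\le i<r$,
$$|W_{i+1}-W_i|=|T^{i-2}(T^2e)(v)|\le(C/d)\,W_{i-2}.$$
Since $r/d\to0$, we conclude that $W_i=\alpha+o(1)$ for all $1\le i\le r$ and all four values of $s$. Expanding $(\pi-1)^2$ completes the proof. ∎

### 3.4. Completion of the proof

*Proof of Theorem 1.3.* Put $a=(m/\sqrt d)^k(|S_k|/n)^{1/2}$, so that $aF=(m/\sqrt d)^k1_{S_k}$. Then $\sqrt n|a|\asymp|m|^k=n^{-o(1)}$. In particular, any vector of Euclidean norm $n^{-c}$ is $o(a)$.

Define $\psi_0$ on $S_i$ to be $(m/\sqrt d)^i\pi$ for $0\le i\le r$, $(m/\sqrt d)^i$ for $r<i<k$, and zero for $i\ge k$. Put $\psi_0=0$ on the other components of the graph.

*The equation inside the ball.* We claim that on $V^c$,
$$(E-\hat A)\psi_0=\sqrt d\,(m/\sqrt d)^k1_{S_{k-1}}-aF/m+o(a).\tag{3.5}$$
By (3.1), $\|\hat A_{B_{k-1}}\|_{op}\le C$. The same bound holds for the normalized adjacency matrix of any subgraph of $B_{k-1}$.

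On $B_{r-1}\setminus V$, the left side of (3.5) comes only from the edges outside the tree. By Lemmas 3.2(c) and 3.3 and the Cauchy–Schwarz inequality, its squared Euclidean norm there is at most
$$C\sum_{k/3<i\le r}m^{2i}\big(|O_i|/d^i\big)^{1/2}\le C\sum_{i\le k-3}m^{2i}\big(d^{\,i+2-k}+n^{-1/4}\big)^{1/2}=o(m^{2k}).$$

Outside $B_{r-1}$, only the values of $\psi_0$ on $S_{r-1},\dots,S_{k-1}$ matter. By Lemma 3.3, we may replace $\pi$ by $1$ there at a cost of $o(a)$. Then (3.5) follows from Lemma 3.2(d) and $E=m+1/m$.

*The equation outside the ball.* Apply Corollary 2.3 with $S=B_k$ and $f=F$. The vector $g$ is spread by Lemma 3.2(d). Moreover,
$$\xi=(1+o(1))\big(\mathrm{Bin}(|S_k|,p)-\mu_k\big)/\sqrt{\mu_k}$$
has variance one and a bounded fourth moment. If $0<\theta<\infty$, its limit $\xi_\infty$ is the standardized Poisson variable with parameter $\theta\lim\alpha$. Otherwise $\mu_k\to\infty$, and $\xi_\infty$ is standard normal.

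Take $w=\varphi(K)g$ as in Step 4 of Proposition 2.6, for the limiting value of $E$. Then $\langle w\rangle\to0$ and $(E-K)w=g+o(1)$. So outside $B_k$ we have $(E-H)w=g+q+o(1)$, with a bounded constant $q$. On $B_k$, the last statement of Corollary 2.3 gives $Hw=mF+o(1)$. Together with Lemma 3.2(d), this yields
$$a(E-H)(F+w)=aF/m-\sqrt d\,(m/\sqrt d)^k1_{S_{k-1}}+aq1+o(a).\tag{3.6}$$

Put $\psi=\psi_0+a(F+w)$. Add (3.5) and (3.6), and use (3.1) and $\langle F+w\rangle\to0$. On $V^c$ we obtain
$$(E-\hat A)\psi=aq'1+o(a),\qquad q'=o(\sqrt d).\tag{3.7}$$

*Comparison with the eigenvector.* The vector $e=u/u(v)-\psi$ vanishes at $v$, and $e1_V=o(a)$. For $u$, this follows from Theorem 3.1(1). For $aw$, it holds because $w$ is spread. For $\psi_0+aF$, it holds because $V\setminus\{v\}$ has at most $n^{1/20}$ elements, all farther than $k/3$ from $v$, where $|\psi_0+aF|\le(C/\sqrt d)^{k/3}=n^{-1/6+o(1)}$.

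By (3.1), the block of $\hat A$ between $V$ and $V^c$ has bounded norm. Hence (3.7) gives
$$(E-\hat A_{V^c})(e1_{V^c})=-aq'1_{V^c}+o(a).$$
The resolvent $R=(E-\hat A_{V^c})^{-1}$ is bounded, by Theorem 3.1(2). Also, $(E-\hat A_{V^c})1_{V^c}$ equals $-(1+o(1))\sqrt d\,1_{V^c}$ plus a vector of bounded norm. Applying $R$ to this identity gives $\|R1_{V^c}\|=O(d^{-1/2})$. We conclude that $e=o(a)$.

Outside the small set $B_k$ we have $\psi=aw$. By Corollary 2.3 and (1.1), with $\alpha$ replaced by its limit,
$$\mathcal L\Big(\frac u{m\,a\,u(v)}\Big)\to\xi_\infty+\frac Z{\sqrt{\alpha-2}}.$$
For $0<\theta<\infty$, this is the limit law of $X$. For $\theta\in\{0,\infty\}$, both this law and the limit law of $X$ are centered and normal, so they agree after rescaling. The statement about nodal domains follows from Lemma 2.1(d), as before. ∎

*Proof of Corollary 1.4.* (1) In this range, w.h.p. all non-leading eigenvalues are at most $(2+o(1))\sigma$ in absolute value; see [1, 18] for sparse graphs and [20] for denser ones. Since $b_*>1$, Theorem 1.1 applies.

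(2) Let $\Phi$ be the normal distribution function, and put $\mu=\alpha\theta$. Consider
$$\beta(\alpha)=\sum_{i\ge0}e^{-\mu}\frac{\mu^i}{i!}\,\Phi\Big((i-\mu)\sqrt{(\alpha-2)/\mu}\Big).$$
This function is analytic on $(2,\infty)$, because $\Phi$ is bounded in the sector $|\arg z|<\pi/4$. The standardized Poisson variable has third moment $\mu^{-1/2}$. So, as $\alpha\downarrow2$,
$$\beta(\alpha)=\frac12-\frac{(\alpha-2)^{3/2}}{6\sqrt{2\pi\mu}}+O\big((\alpha-2)^{5/2}\big).$$
Thus $\beta\ne1/2$ outside a discrete set. Choose $\alpha\in(\alpha'_b,\alpha_b)$ with $\beta(\alpha)\ne1/2$. By [1], w.h.p. there is an eigenvalue $(\Lambda(\alpha)+o(1))\sqrt d$, and Theorem 1.3 applies to it.

(3) Here $\alpha_b'=2$ and $b>1$. Given $\varepsilon$, take $\delta$ from Theorem 1.1, and take $E_0=2+\delta/2$ in Theorem 1.3. Together the two theorems cover all non-leading eigenvectors. If $|\log\theta_n|\to\infty$, then $\mathbb P(X>0)\to1/2$ uniformly, so balance holds. Otherwise part (2) applies along a subsequence. ∎

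## 4. Appendix

*Proof of Lemma 2.1.* (a) Chernoff's bound gives $\mathbb E|D|\le ne^{-d/3}$ and $\mathbb E|N(D)|\le Cnde^{-d/4}$. So the bounds on these sets follow from Markov's inequality.

For the norm we use [14, Theorem 1.1], which extends a result of Feige and Ofek [10]. It states that w.h.p., if the edges at any set of at most $10n/d$ vertices are removed and the remaining degrees are at most $d'$, then the new adjacency matrix $A'$ satisfies $\|A'-\mathbb EA\|_{op}\le C(\sqrt d+\sqrt{d'})$. Apply this to $D$ and restrict to $D^c$.

(b) By density, it is enough to consider $G=(H-z)^{-1}$ with a fixed $z\notin\mathbb R$. Let $G^{(x)}$ be the resolvent with the vertex $x$ removed. For $y\ne x$,
$$G_{xx}^{-1}=-z-\sum_{i,l}H_{xi}G^{(x)}_{il}H_{lx},\qquad G_{xy}=-G_{xx}\sum_iH_{xi}G^{(x)}_{iy}.$$
We have $\mathbb EH_{12}^4\le1/(n\sigma^2)$. Given $G^{(x)}$, the quadratic form therefore has mean $\frac1n\operatorname{Tr}G^{(x)}$ and variance $O(\sigma^{-2})$. The semicircle law for $d\to\infty$ [19] then shows that $G_{xx}\to\int(t-z)^{-1}d\rho(t)$ in mean.

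The second identity gives $\mathbb E|G_{xy}|^4\le C/(n\sigma^2)$. Hence $\mathbb E\max_{y\ne x}|G_{xy}|^4=O(\sigma^{-2})$. Markov's inequality completes the proof.

(c) Since $(1-p)^{1/p}\ge1/4$, a vertex outside $Y$ has the first property with probability at least $1/4$, and the second with probability at least $p|Y'|/4$. These events are independent for different vertices. Hoeffding's inequality gives a failure probability $e^{-cn}$, while there are only $e^{o(n)}$ pairs $(Y,Y')$.

(d) The probability of failure is at most $4^n(1-p)^{\varepsilon^2n^2}$.

(e) The expected number of exceptional sets of size $i$ is at most
$$\Big[\frac{en}i\exp\big(-(n-i)p(1-p)^{i-1}\big)\Big]^i.$$
Let $\gamma>0$ be small in terms of $\varepsilon$. For $i\le\gamma/p$, the bracket is at most $en\,e^{-(1-2\gamma)d}=o(1)$. For $\gamma/p<i\le1/p$, it is at most $(ed/\gamma)e^{-d/5}=o(1)$. Summing over $i$ proves the claim. ∎
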